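# The sharp constant in Cartan's lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every monic polynomial $p$, the set $\{|p|\le 1\}$ can be covered by discs whose radii have sum at most $2$. This constant is best possible. It replaces Cartan's $2e$ (1928) and Pommerenke's $2.59$ (1960), and answers a question of Erdős. It follows that the one-dimensional Hausdorff content of a compact plane set is at most four times its logarithmic capacity.

## 1. Introduction

Let $p$ be a monic polynomial of degree $n\ge1$. Cartan's lemma [3] says that $\{|p|\le1\}$ can be covered by discs whose radii have sum at most $2e$. Pommerenke [10, Satz 3] lowered the constant to $2.59$, which to my knowledge was the best known bound. Erdős asked whether the constant can be taken to be $2$; see [4] and [1, Problem 509]. This was known when the set is connected [9]. Pólya [7] proved the weaker statement that every orthogonal projection of the set has length at most $4$.

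Eremenko and Hayman [5], following Borwein [2], point to the precise form of Cartan's lemma as a missing ingredient in the study of lemniscates. The length problem of their paper has since been solved by Tao [13] for large degrees and by Zhang [14] for all degrees. Those papers do not determine Cartan's constant. We do so here.

**Theorem 1.** *For every monic polynomial $p$ of degree $n\ge 1$, the set $\{z:|p(z)|\le1\}$ can be covered by at most $n$ closed discs whose radii have sum at most $2$.*

No smaller constant works for all $n$. Indeed, if $T_n$ is the Chebyshev polynomial, then $T_n(2^{1/n-1}z)$ is monic and is bounded by $1$ on a segment of length $2^{2-1/n}$.

**Corollary 2.** *Let $\varepsilon>0$.*

*(a) Every compact $K\subset\mathbb C$ can be covered by finitely many discs whose radii have sum at most $2\operatorname{cap}K+\varepsilon$. In particular $\mathcal H^1_\infty(K)\le4\operatorname{cap}K$, with equality for segments.*

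*(b) If $\mu$ is a compactly supported probability measure and $H>0$, then $\int\log|z-\zeta|\,d\mu(\zeta)\ge\log H$ outside countably many discs whose radii have sum at most $2H+\varepsilon$.*

**The method.** To an open set $U$ we attach a concave function $\Psi(y)$. It is the least cost of covering $U$ by discs, when uncovered area is paid for and a disc costs the area of its central strip of half-width $y$. One should think of $\Psi(y)$ as the area of $U^*\cap\{|\operatorname{Im}z|\le y\}$ for a symmetric model $U^*$ of $U$. The model has the same area as $U$, and its half-length is the least sum of radii needed to cover $U$.

The main work is an isoperimetric inequality for this rearrangement (Proposition 9). We then apply the length–area method to the level curves of $|p|$, with a weight modelled on confocal ellipses. The length–area method is classical; without a weight it gives Pommerenke's value $\frac\pi2\sqrt e=2.589\ldots$. We also use the perimeter estimate behind circular symmetrization [8].

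**Notation.** $D(c,r)$ is a closed disc, $r=0$ being allowed, and $D_r=D(0,r)$. We write $|\cdot|$ for area or angular measure, and $\ell$ for length. A convex polygon may degenerate to a point or a segment. The perimeter of a segment is twice its length, so $\operatorname{Per}(Z+T)=\operatorname{Per}Z+\operatorname{Per}T$ always holds.

## 2. The cost of covering by one disc

Put
$$S(r,y)=|D_r\cap\{|\operatorname{Im}z|\le y\}|=4\int_0^y\sqrt{(r^2-s^2)_+}\,ds .$$
For $0<y\le r$ we have
$$\partial_rS=4r\arcsin(y/r),\qquad \partial_yS=4\sqrt{r^2-y^2}.\tag{1}$$
For a bounded measurable set $A$ and $y\ge0$ define
$$\psi_A(y)=\min_{c,r}\ \big(|A\setminus D(c,r)|+S(r,y)\big).$$
This function is concave, nondecreasing and Lipschitz. It satisfies $\psi_A(0)=0$, $\psi_A\le|A|$ and $\psi_A\le\psi_B+|A\setminus B|$. A disc of radius $r\le y$ is never better than one of radius $0$.

The *trace* of $A$ on $\partial D(c,r)$ is $E=\{\omega\in\mathbb R/2\pi\mathbb Z: c+re^{i\omega}\in\operatorname{int}A\}$. Call $E$ *$\Theta$-balanced* if
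$$|E|=4\Theta,\qquad \int_Ee^{i\omega}d\omega=0 .$$
Suppose the circle meets $\partial A$ in a finite set. Then $|A\cap D(c,r)|$ is differentiable there, with derivative $r|E|$ in $r$ and gradient $r\int_Ee^{i\omega}d\omega$ in $c$. So, under this finiteness assumption,
$$\text{a minimizing disc with } r>y>0 \text{ has an } \arcsin(y/r)\text{-balanced trace.}\tag{2}$$

**Lemma 3.** *Let $E$ be $\Theta$-balanced, with $0<\Theta<\pi/2$.*

*(i) The closed curve $\omega\mapsto\int_{E\cap[0,\omega]}ie^{is}ds$, $0\le\omega\le2\pi$, lies in a disc of radius $\sin\Theta$.*

*(ii) $\big|\int_{E'}e^{i\omega}d\omega\big|\le2\sin\Theta$ for every measurable $E'\subset E$.*

*(iii) Arcs contained in $E$ have length at most $2\Theta$. Arcs disjoint from $E$ have length at most $\pi-2\Theta$.*

*Proof.* Let $\rho$ be the radius of the smallest enclosing circle. The curve touches this circle at the ends of a diameter or at the vertices of an acute triangle. These points divide the curve into pieces with chords $2\rho\sin\eta_i$, where $0<\eta_i\le\pi/2$ and $\sum\eta_i=\pi$. Some piece corresponds to a subset of $E$ of measure $m\le4\Theta\eta_i/\pi\le\pi$. Its chord is at most $2\sin(m/2)$, so
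$$\rho\sin\eta_i\le\sin(2\Theta\eta_i/\pi)\le\sin\Theta\,\sin\eta_i .$$
The last step holds because $\sin(\lambda\Theta)/\sin\Theta$ is nondecreasing on $(0,\pi/2]$ when $0<\lambda\le1$. This proves (i).

The integral of $\cos(\omega-\omega_0)$ over $E'$ is largest when $E'$ is the part of $E$ in a half-circle. So (i) gives (ii). Applying (ii) to $E$ and to its complement, which is $(\pi/2-\Theta)$-balanced, gives (iii). ∎

The next fact is known in convex geometry; we include a proof.

**Lemma 4.** *If $C$ is a convex body of inradius $\rho$, then $|C\cap D(c,r)|\le S(r,\rho)$ for all $c,r$. Consequently $\psi_C(y)=|C|$ for $y\ge\rho$.*

*Proof.* By approximation we may take $C$ to be a polygon. The function $m(r)=\max_c|C\cap D(c,r)|$ is locally Lipschitz and equals $\pi r^2$ for $r\le\rho$. At a point of differentiability $r>\rho$, a maximizing circle has a $\Theta$-balanced trace for some $\Theta$, and $m'(r)=4r\Theta$. If $\Theta>0$, Lemma 3(iii) shows that $C$ contains the concentric disc of radius $r\sin\Theta$. Hence $m'(r)\le4r\arcsin(\rho/r)$. Now integrate, using (1). ∎

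**Lemma 5.** *If $Z$ is a convex polygon and $0\le y\le r$, then*
$$\psi_{Z+D_r}(y)\le S(r,y)+y\operatorname{Per}Z .$$

*Proof.* We may assume $0<y<r$, $0\in Z$ and $Z\ne\{0\}$. The function $s\mapsto\psi_{sZ+D_r}(y)$ is Lipschitz on $[0,1]$, and is at most $S(r,y)$ at $s=0$. It suffices to bound its upper right derivative by $y\operatorname{Per}Z$ for $s>0$.

Put $F=sZ+D_r$ and let $D$ be a minimizing disc, of radius $R$. Since $F$ contains a disc of radius $r>y$, we have $\psi_F(y)<|F|$, so $R>y$.

The disc $D$ is not a disc of radius $r$ centred at a vertex of $sZ$. Otherwise we could move its centre to the midpoint of an edge at no cost, and then lower the cost by enlarging it. Thus $\partial D\cap\partial F$ is finite. By (2) the trace is $\Theta$-balanced, with $R\sin\Theta=y$.

Each arc of the trace has the same endpoints $a_j,b_j$ as an arc $\gamma_j$ of $\partial F\setminus D$, and these arcs make up $\partial F\setminus D$. By Lemma 3, $|a_j-b_j|\le2y<2r$.

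*Claim: $\gamma_j$ lies in the intersection of the two discs of radius $r$ whose boundaries pass through $a_j$ and $b_j$.*

Drop the index. For $z\in\partial F\setminus\{a,b\}$ put $\chi(z)=\pi-\angle azb$. Then $\chi=\chi_1+\chi_2$, where $\chi_1,\chi_2$ are the angles that $[z,a]$ and $[z,b]$ make with the tangent at $z$. A disc of radius $r$ in $F$ touches $\partial F$ at $z$, so $|z-a|\ge2r\sin\chi_1$ and $|z-b|\ge2r\sin\chi_2$. If $\chi\le\pi/2$, the cosine rule gives $|a-b|\ge2r\sin\chi$. Hence $\chi$ omits the interval $(\chi_0,\pi/2]$, where $\chi_0=\arcsin(|a-b|/2r)$.

The two one-sided limits of $\chi$ at $a$ have sum $\pi$. They are not both $\pi/2$, since a normal chord of $F$ has length at least $2r$. So $\chi\le\chi_0$ along one of the two arcs of $\partial F$ from $a$ to $b$.

Suppose this is not the arc $\gamma_j$. Then the part of $F$ on the side of $[a,b]$ containing the centre of $D$ lies in the half-disc with diameter $[a,b]$. That half-disc meets $\partial D$ only at $a$ and $b$. The trace would then be a single arc, which is not balanced. This proves the claim.

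By the claim, $\gamma_j$ lies in every disc of radius at most $r$ containing $a_j$ and $b_j$. Translate the arcs $\gamma_j$ and join them end to end in their cyclic order. Since the trace is balanced, they form the boundary of a convex body $B$. By Lemma 3(i) the junction points lie in a disc of radius $y$. Hence so does $B$, and we centre that disc at $0$.

Write $h$ for support functions and $\nu$ for outer normals. Keeping $D$ fixed, we see that the derivative in question is at most
$$\int_{\partial F\setminus D}h_Z(\nu)\,d\ell=\int_{\partial B}h_Z(\nu)\,d\ell=\int_{\partial Z}h_B(\nu)\,d\ell\le y\operatorname{Per}Z .$$
The second equality is the symmetry of mixed area [12]. ∎

## 3. Covering a disc with attached caps

Throughout Sections 3 and 4, $\phi:[0,\infty)\to[0,1]$ is Lipschitz, concave and nondecreasing, with $\phi(0)=0$. For Lipschitz $\psi$ with $\psi(0)=0$, put
$$L_Y(\psi)=\int_0^Y\phi'\psi'\,dy,\qquad N(Y)=4\int_0^Y\sqrt{1-\phi^2}\,dy .$$
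Integration by parts shows that $L_Y(\psi)$ is the integral of $\psi$ against a positive measure on $[0,Y]$. Thus **$L_Y$ is linear and monotone in $\psi$.**

### Caps and configurations

A *cap* of centre $c$ and radius $r$ consists of:

- an arc $\alpha$ of $\partial D(c,r)$, with endpoints $a,b$ and angular length $2\theta\in(0,\pi)$;
- a convex polygon $C\supset\alpha$ whose boundary contains the chord $[a,b]$.

We call $\theta$ the *angle* of the cap, the path $\partial C\setminus(a,b)$ its *rim*, and $|C\setminus D(c,r)|$ its *exposed area*. The vertices interior to the rim are its *corners*; there is at least one. The interior angles of $C$ at $a$ and $b$ are the *base angles*. Each lies in $[\theta,\pi]$, and their sum is the total turning of the rim. The cap is *tapered* if this sum is less than $\pi$ and $\alpha\cap\partial C=\{a,b\}$.

A *configuration* for a set $A$ consists of a radius $r$, a convex polygon $Z$, and finitely many caps of radius $r$ with centres in $Z$, such that
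$$A\subset(Z+D_r)\cup\bigcup_jC_j .$$
The caps may overlap. Let $\theta_j,\ell_j,V_j$ be their angles, rim lengths and exposed areas. The *budget* of the configuration is $Q=\operatorname{Per}Z+\sum\ell_j$. By Lemma 5,
$$\psi_A(y)\le G(y):=S(r,y)+y\operatorname{Per}Z+\sum_jV_j\qquad(0\le y\le r).\tag{3}$$

We use four operations on configurations. Each replaces rims by non-overlapping subpaths, so no corners are ever created.

**Splitting.** If $\alpha$ touches the rim at an interior point $z$, replace the cap by the two caps cut off by $[a,z]$ and $[z,b]$. Angles, rim lengths and exposed areas add. We always split when possible.

**Opening.** For a given cap let $T=\{w:\alpha+w\subset C\}$. This is a convex polygon containing $0$. It is defined by the inequalities $w\cdot\nu\le h_C(\nu)-h_\alpha(\nu)$, where $\nu$ runs over the side normals of $C$.

The boundary of $T+\operatorname{conv}\alpha\subset C$ consists of translates of the edges of $T$, the chord, and arcs $\alpha_i+w_i$. Here the $\alpha_i$ subdivide $\alpha$ and the $w_i$ are vertices of $T$. By the defining inequalities, all the straight parts lie on $\partial C$. So each arc $\alpha_i+w_i$ cuts off a cap from $C$. Replace the old cap by these caps, and $Z$ by $Z+T$. The rim length drops by $\operatorname{Per}T$. Thus $Q$ and $\sum\theta_j$ are unchanged.

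If opening and splitting leave a single cap, that cap is tapered. Indeed, its translation vector maximizes over $T$ the forward component normal to the chord. If its base angles had sum at least $\pi$, the arc could slide farther forward between the first and last sides of its rim, a contradiction.

The number of caps is bounded by the number of corners. Hence **finitely many openings and splittings make all caps tapered, without changing $r$, $Q$ or $\sum\theta_j$, and without increasing $\max\theta_j$.**

### Growth and advance

Start from a configuration of tapered caps and fix a small $\delta>0$. Constants in $O(\cdot)$ may depend on this starting configuration, but not on $\delta$. Later rims are subpaths of the starting ones, so all later angles are at most some fixed $\theta_*<\pi/2$.

For a tapered cap and $\rho$ slightly larger than $r$, let $a_\rho,b_\rho$ be the points of the first and last sides of the rim at distance $\rho$ from $c$. Let $C_\rho$ be the part of $C$ beyond $[a_\rho,b_\rho]$, and let $2\tau(\rho)$ be the angle this chord subtends at $c$.

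The two sides make angles $\chi_1,\chi_2\in(-\pi/2,\pi/2)$ with the radial directions, counted positive away from the cap. The base angles of $C_\rho$ are $\pi/2+\tau+\chi_i$, so $\chi_1+\chi_2<-2\tau$. Therefore
$$2\rho\tau'=\tan\chi_1+\tan\chi_2\le2\tan\frac{\chi_1+\chi_2}2\le-2\tan\tau .$$
Thus both $\tau$ and $\rho\sin\tau$ are nonincreasing.

**Growth** applies to all caps at once. Keep $Z$ and the centres, change the radius to $\rho$, and replace each $C$ by $C_\rho$.

**Advance** applies to one cap. Keep the radius $r$ and replace $C$ by $C_\rho$. Define $d\ge0$ and the new angle $\theta'\le\theta$ by
$$\rho e^{i\tau(\rho)}=d+re^{i\theta'} .$$
Let $\mathbf e$ be the unit vector from $c$ towards the midpoint of $[a_\rho,b_\rho]$. The new centre is $c+d\mathbf e$. Replace $Z$ by $Z+[0,d\mathbf e]$, which increases its perimeter by $2d$.

In one *step* of either operation, $\rho$ increases from $r$ to $r+\delta$. We stop earlier if an endpoint reaches a corner or a new arc touches its rim. We then split where possible, and discard any cap that has shrunk to a point.

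A full step removes at least $2\delta$ of rim, and the number of early stops is bounded in terms of the number of corners. So every sequence of steps is finite. The radii stay bounded, since the increase in radius is at most the rim length removed.

In one step, endpoints and angles change by $O(\sqrt\delta)$, and $d=O(\delta)$. Since $\theta\le\theta_*$, for small $\delta$ the old endpoints $a,b$ lie in the interior of the new disc. This has two consequences. The new arc does not meet the first or last side again, so we do obtain a cap. Also the quadrilateral $C\setminus C_\rho$ lies in the new disc, so we still have a configuration for $A$.

We record the effect of a step. If $m$ endpoints move with angular velocities $\omega_i'(\rho)$, rim is removed at the rate
$$\sum_i\sqrt{1+\rho^2\omega_i'^2}\ \ge\ \sqrt{m^2+\rho^2\Big(\sum_i|\omega_i'|\Big)^2}.$$
Put $\vartheta=\frac12\sum\theta_j$. For a growth step with at least two caps we have $m\ge4$ and $\sum|\omega_i'|\ge4|d\vartheta/d\rho|$. Hence
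$$\text{rim removed}\ge4\big|\rho e^{i\vartheta(\rho)}-re^{i\vartheta(r)}\big|,\qquad \text{exposed area removed}=\int_r^\rho4s\,\vartheta(s)\,ds.\tag{4}$$
For an advance step,
$$\text{rim removed}\ge2\big|d+re^{i\theta'}-re^{i\theta}\big|,\qquad \text{exposed area removed}\le2d\big(r\sin\theta+O(\sqrt\delta)\big).\tag{5}$$
The first estimate in (5) is the case $m=2$. For the second, the part of $C$ in the new disc lies in a strip parallel to $\mathbf e$ of width $2r\sin\theta+O(\sqrt\delta)$. Each line parallel to $\mathbf e$ meets the new disc minus the old one in length at most $d$.

### The covering estimate

**Lemma 6.** *Suppose $A$ has a configuration of radius $R$ and budget $Q$, whose caps are tapered and satisfy*
$$\sum\theta_j=2\Theta,\qquad \max\theta_j\le\Theta\le\pi/2 .$$
*Then for $0<Y\le R\sin\Theta$,*
$$L_Y(\psi_A)+N(Y)\le Q+4R\cos\Theta-4(1-\phi(Y))\sqrt{R^2-Y^2}.$$

*Proof.* Perform steps by the following rule until no caps remain.

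- If $\max\theta_j\le\vartheta$, so that there are at least two caps, perform a growth step.
- Otherwise, advance the cap of largest angle.

Index the configurations by $k=0,\dots,k^*$. The numbers $\vartheta_k$ decrease from $\Theta$ to $0$.

At all times $\max\theta_j\le\vartheta+O(\sqrt\delta)$. Indeed, angles never increase, and a step lowers $\vartheta$ by $O(\sqrt\delta)$. At most one angle exceeds $\vartheta$, and advancing that cap does not increase its excess.

Put
$$v_k=\tfrac14\operatorname{Per}Z_k+r_ke^{i\vartheta_k},\qquad y_k=\operatorname{Im}v_k .$$
By (4), a growth step removes at least $4|v_{k+1}-v_k|$ of rim. In an advance step, $\vartheta_k-\vartheta_{k+1}=(\theta-\theta')/2$, and these four angles are within $O(\sqrt\delta)$ of each other. So
$$4(v_{k+1}-v_k)=2\big(d+re^{i\theta'}-re^{i\theta}\big)+O(\sqrt\delta)\,(\theta-\theta').$$
Using (5) and summing over all steps, we get
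$$4\sum_k|v_{k+1}-v_k|\le Q-\operatorname{Per}Z_0+O(\sqrt\delta).\tag{6}$$

Let $G_k$ be the function in (3) for the $k$th configuration. Compare the area estimates in (4) and (5) with (1). This gives a positive $\eta=O(\sqrt\delta)$ such that
$$G_k(y)\le G_{k+1}(y)\qquad\text{whenever } y_k+\eta\le y\le R.\tag{7}$$
For $0\le y\le Y$ define
$$k(y)=1+\max\{k<k^*:y_k+\eta>y\},\qquad \xi(y)=\tfrac14\operatorname{Per}Z_{k(y)}+\sqrt{r_{k(y)}^2-y^2}.$$
Both functions are nonincreasing, and $k(0)=k^*$. The function $y\mapsto G_{k(y)}(y)$ vanishes at $0$. It has derivative $4\xi$ between its jumps, and by (7) it jumps only downwards. Thus (3) gives
$$\psi_A(y)\le4\int_0^y\xi,\qquad\text{and so}\qquad L_Y(\psi_A)\le4\int_0^Y\xi\,\phi'\,dy .\tag{8}$$
Also $y_{k(y)}=y+O(\sqrt\delta)$. Hence $\zeta(y):=\xi(y)+iy$ satisfies $\zeta(y)=v_{k(y)}+O(\delta^{1/4})$.

Fix a partition $Y=s_0>s_1>\dots>s_m=0$. Since $|\zeta(Y)-v_0|\ge\xi(Y)-\frac14\operatorname{Per}Z_0-R\cos\Theta$, inequality (6) gives
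$$\sum_{i=1}^m|\zeta(s_i)-\zeta(s_{i-1})|\le\tfrac14Q+R\cos\Theta-\xi(Y)+o(1)\qquad(\delta\to0).$$
As $\xi$ is nonincreasing, summation by parts gives
$$\int_0^Y\xi\phi'\le\phi(Y)\xi(Y)+\sum_i\phi(s_{i-1})\big(\xi(s_i)-\xi(s_{i-1})\big).$$
Combine these with (8) and the Cauchy–Schwarz inequality in $\mathbb R^2$:
$$\tfrac14L_Y(\psi_A)+\sum_i\sqrt{1-\phi(s_{i-1})^2}\,(s_{i-1}-s_i)\le\tfrac14Q+R\cos\Theta-(1-\phi(Y))\xi(Y)+o(1).$$
Finally $\xi(Y)\ge\sqrt{R^2-Y^2}$. Let $\delta\to0$, and then refine the partition. ∎

## 4. Isoperimetric inequalities

**Lemma 7.** *Let $C$ be a convex body of inradius $\rho$. Then*
$$L_Y(\psi_C)+N(Y)\le\operatorname{Per}C-4(1-\phi(Y))\sqrt{\rho^2-Y^2}\qquad(0<Y\le\rho),\tag{9}$$
$$L_Y(\psi_C)+N(\min(Y,\rho))\le\operatorname{Per}C\qquad(Y>0).\tag{10}$$

*Proof.* Approximating from outside, we may take $C$ to be a polygon without parallel sides. The points of contact of its incircle cut $C$ into tapered caps and a polygon inside the incircle. The angles of the caps are less than $\pi/2$ and have sum $\pi$. Apply Lemma 6 with $Z$ a point, $R=\rho$, $\Theta=\pi/2$ and $Q=\operatorname{Per}C$. This gives (9). Inequality (10) follows, because $\psi_C$ is constant on $[\rho,\infty)$ by Lemma 4. ∎

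**Lemma 8.** *Let $D$ be a disc of radius $R$, let $0<\Theta<\pi/2$, and put $Y=R\sin\Theta$. Let $A$ be a finite union of Jordan domains with analytic boundaries and disjoint closures, each meeting $\operatorname{int}D$. Suppose that $\partial A\cap\partial D$ is finite and that the trace $E$ of $A$ on $\partial D$ is $\Theta$-balanced. Then*
$$L_Y(\psi_A)+N(Y)\le\ell(\partial A\setminus D)+4\phi(Y)R\cos\Theta .$$

*Proof.* Centre $D$ at $0$ and put $P=\ell(\partial A\setminus D)$. Call the components of $A\setminus D$ *arms*.

If two Jordan curves have at least two common points, every component of the complement of their union is a Jordan domain [6]. Since $|E|<2\pi$, no component of $A$ contains $\operatorname{int}D$. It follows that each arm is a Jordan domain. Its boundary consists of *free arcs* on $\partial A$ and at least one *foot* on $\partial D$. Up to finitely many points, the feet of all the arms partition the trace.

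*Case 1: the closure of some arm lies in no sector at $0$ of opening less than $\pi$.*

The set $\Sigma$ of arguments of points of $A\setminus D$ then contains an open half-circle. The integral of $e^{i\omega}$ over a half-circle has modulus $2$. So Lemma 3(ii) gives $|\Sigma\setminus E|\ge2-2\sin\Theta$.

Almost every ray from $0$ with argument in $E$ meets $\partial A\setminus D$ at least once. Almost every ray with argument in $\Sigma\setminus E$ meets it at least twice. Thus
$$\int_{\partial A\setminus D}|d\arg z|\ge4\Theta+4-4\sin\Theta .$$

Let $H=\operatorname{conv}(D\cup\bar A)$. We use Crofton's formula: length is half the integral, over lines, of the number of intersections. Since $D\cup\bar A$ is connected, the lines that meet $H$ and miss $D$ contribute at least $\operatorname{Per}H-2\pi R$ to $P$.

A line through a point $z\notin D$ meets $D$ when its normal $e^{i\omega}$ is within $\arcsin(R/|z|)$ of the direction $iz$. Such lines contribute $\frac12\int|e^{i\omega}\cdot dz|\,d\omega\ge R\,|d\arg z|$ to a length element $dz$ at $z$. Therefore
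$$\operatorname{Per}H\le P+4R\big(\tfrac\pi2-\Theta-1+\sin\Theta\big)\le P+4R\cos\Theta .$$
The last step is $\frac\pi2-\Theta\le\int_\Theta^{\pi/2}(\sin s+\cos s)\,ds$. As $\psi_A\le\psi_H$ and $H$ has inradius at least $R$, the lemma follows from (9).

*Case 2: the closure of each arm lies in a sector at $0$ of opening less than $\pi$.*

We first enclose each arm $W$ in a cap. Let $P_W$ be the length of its free arcs, and put $H=\operatorname{conv}\bar W$, so that $0\notin H$.

The set $H\cap\partial D$ is a single arc. Indeed, a ray from $0$ passing between two of its points meets $H$ inside $D$, and meets $\bar W$ outside $\operatorname{int}D$. Let this arc have angular length $2\theta_W<\pi$. It contains all the feet of $W$. Since $H$ has no extreme points in $\operatorname{int}D$, the chord of this arc lies on $\partial H$.

Let $a_0,b_0$ be the first and last points of $\partial W\cap\partial D$ along this arc. The chord $[a_0,b_0]$ is a crosscut of the exterior of $W$. Its side facing $0$ belongs to the unbounded piece, so the bounded piece contains the circular segment on its other side. Hence the arc $\Gamma_1$ of $\partial W$ bordering the bounded piece contains all the feet. The complementary arc $\Gamma_0$ is free, and $\Gamma_0\cup[a_0,b_0]$ encloses $W$. Thus
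$$\operatorname{Per}H\le\ell(\Gamma_0)+|a_0-b_0|.$$
Clearly $|a_0-b_0|\le2R\sin\theta_W$. Integrating $dz$ along $\Gamma_1$ and applying Lemma 3(ii) to the feet also gives $|a_0-b_0|\le P_W-\ell(\Gamma_0)+2R\sin\Theta$. So
$$\operatorname{Per}H-2R\sin\theta_W\le P_W-2R(\sin\theta_W-\sin\Theta)_+ .$$

Fix $\varepsilon>0$. Approximate each $H$ from outside by a polygon, keeping the chord on its boundary. Take $Z=\{0\}$, and then make the caps tapered. With $\theta_0=\max_W\theta_W$, we obtain a configuration of radius $R$ in which
$$\sum\theta_j\ge2\Theta,\qquad\max\theta_j\le\theta_0,\qquad Q\le P+\varepsilon-2R(\sin\theta_0-\sin\Theta)_+ .\tag{11}$$

Now advance the caps whose angle exceeds $\Theta$, stopping a step if the angle reaches $\Theta$, until all angles are at most $\Theta$. By (5), an advance from $\theta$ to $\theta'$ lowers $Q$ by at least $2R\int_{\theta'}^\theta\sin s\,ds$. If now $\sum\theta_j\ge2\Theta$, advance further until equality holds.

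Suppose instead that now $\sum\theta_j<2\Theta$. The quantity $\sum\min(\theta_j,\Theta)$ has not decreased during these advances and splittings. So there were never two caps of angle at least $\Theta$. The intervals $[\theta',\theta]$ traversed are therefore non-overlapping subintervals of $[\Theta,\theta_0]$. Their total length is at least the deficit $\Delta=2\Theta-\sum\theta_j$.

Add new caps, namely triangles bounded by the chords and end tangents of short arcs of $\partial D$. Choose them with total angle $\Delta$ and total rim length at most $2R\Delta+\varepsilon$. The net increase of $Q$ since (11) is at most
$$2R\int_\Theta^{\theta_0}(1-\sin s)\,ds+\varepsilon\le2R(\sin\theta_0-\sin\Theta)+\varepsilon .$$

In either event the hypotheses of Lemma 6 hold with $Q\le P+2\varepsilon$. Apply it with $Y=R\sin\Theta$, and let $\varepsilon\to0$. ∎

### Several discs

For a nonempty bounded open set $U$ with finitely many components, define
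$$\Psi_U(y)=\min\sum_i\psi_{A_i}(y).$$
The minimum is over all ways of grouping the components into disjoint sets $A_i$. An *optimal system at $y$* is a minimizing grouping, together with a minimizing disc $D^i$ for each $A_i$. We always take each radius to be $0$ or greater than $y$. The *uncovered boundary* of the system is $\bigcup_i(\partial A_i\setminus D^i)$.

The function $\Psi_U$ is concave, nondecreasing and Lipschitz, with $\Psi_U(0)=0$. It equals $|U|$ once $\pi y^2\ge|U|$. Let $M>0$ be the least $y$ with $\Psi_U(y)=|U|$. Let $\sigma=-\Psi_U''$. This is a finite positive measure on $(0,M]$, and $\Psi_U'(y)=\sigma((y,\infty))$ almost everywhere.

Given $\beta>0$, put $q=\beta/M$. From now on we take
$$\phi(y)=\frac{\sqrt{1+q^2}\;y}{\sqrt{\beta^2+y^2}}\quad(y\le M),\qquad\phi(y)=1\quad(y\ge M).\tag{12}$$
This function has the properties required in Section 3, and
$$\sqrt{1-\phi(y)^2}=q\,\frac{\sqrt{M^2-y^2}}{\sqrt{\beta^2+y^2}}\qquad(y\le M).\tag{13}$$

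**Proposition 9.** *Let $U$ be a finite union of Jordan domains with analytic boundaries and disjoint closures, none of them a disc. For all but countably many $Y>0$, there is an optimal system at $Y$ whose uncovered boundary has length at least*
$$\lambda(Y):=\int_{(0,Y]}\phi\,d\sigma+N(Y).$$

*Proof.* Every circle meets $\partial U$ in a finite set. Write $\Psi=\Psi_U$, and let $Y\ne M$ be a point where $\Psi$ is differentiable. Integration by parts gives
$$\lambda(Y)=L_Y(\Psi)-\phi(Y)\Psi'(Y)+N(Y).\tag{14}$$

*Suppose $Y<M$.* Take any optimal system at $Y$, and let $P$ be the length of its uncovered boundary. Let $R_i>Y$ be its nonzero radii; there is at least one. As a function of $y$, the cost of this system majorizes $\Psi$ and touches it at $Y$. Hence
$$\Psi'(Y)=4\sum_i\sqrt{R_i^2-Y^2}.$$

For each disc $D^i$ of nonzero radius, let $A_i'$ be the union of the components of $A_i$ that meet $\operatorname{int}D^i$. It has the same trace as $A_i$, so by (2) Lemma 8 applies to it. Let $C_j$ be the closed convex hulls of all the other components of $U$. The boundaries of those components are uncovered up to finitely many points, and have lengths at least $\operatorname{Per}C_j$.

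We have $\Psi\le\sum\psi_{A_i'}+\sum\psi_{C_j}$. Apply $L_Y$, use Lemma 8 and (10), and keep just one of the nonnegative terms $N(Y)$:
$$L_Y(\Psi)+N(Y)\le P+\phi(Y)\Psi'(Y).$$
By (14), this is the assertion.

*Suppose $Y>M$.* The system with all radii $0$ is optimal. So we must prove
$$\ell(\partial U)\ge L_M(\Psi)+N(M).$$
Now let $C_j$ be the closed convex hulls of all the components, with inradii $\rho_j$. By (10) it suffices to show that $\sum_jN(\min(\rho_j,M))\ge N(M)$. This is clear unless $\rho:=\max\rho_j<M$, which we assume.

For each $y<M$ there is a disc $D$ of radius $R>y$ with $|U\cap D|>S(R,y)$. Letting $y\uparrow M$ and passing to a subsequence, we get a disc with $R\ge M$ and $|U\cap D|\ge S(R,M)$. By Lemma 4, $\sum_jS(R,\rho_j)\ge S(R,M)$. With $m(y)=\#\{j:\rho_j>y\}$, this says
$$\int_0^M(m(y)-1)\sqrt{R^2-y^2}\,dy\ge0 .$$
The factor $m-1$ is nonnegative on $(0,\rho)$ and negative on $(\rho,M)$. By (13) and $R\ge M$, the ratio $\sqrt{1-\phi^2}/\sqrt{R^2-y^2}$ is decreasing on $(0,M)$. Hence $\int_0^M(m-1)\sqrt{1-\phi^2}\,dy\ge0$, as required. ∎

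## 5. Proof of Theorem 1

The theorem is trivial for $p=(z-c)^n$, so exclude this case. Then $|p|$ is constant on no circle, since otherwise reflection would put all zeros of $p$ at the centre. Put
$$g=\tfrac1n\log|p|,\qquad U_t=\{g<t\},\qquad\Psi_t=\Psi_{U_t}\qquad(t\ge0).$$
Each $U_t$ has at most $n$ components. Except for finitely many critical values of $t$, it satisfies the hypotheses of Proposition 9, and
$$\int_{\partial U_t}|\nabla g|\,d\ell=2\pi.\tag{15}$$
A grouping of the components of $U_t$ induces one for $U_s$ when $s<t$. So $\Psi_t(y)$ is nondecreasing in $t$.

Let $\sigma_t=-\Psi_t''$ and $w(y)=\beta/(\beta^2+y^2)$. Define
$$f(t,\beta)=\frac1{2\pi}\int_0^\infty\Psi_t(y)\,(-w'(y))\,dy=\frac1{2\pi}\int\arctan\frac y\beta\,d\sigma_t(y),$$
$$J(t,\beta)=-\partial_\beta f=\frac1{2\pi}\int\frac{y}{\beta^2+y^2}\,d\sigma_t(y).$$
We study
$$\Phi(t)=f(t,\beta(t)),\qquad\beta(t)=2\sinh^2t .$$
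The function $f$ is nondecreasing in $t$ and locally uniformly Lipschitz in $\beta>0$. So on each compact subinterval of $(0,\infty)$, $\Phi$ becomes nondecreasing after adding a linear function. Hence $\Phi$ is differentiable almost everywhere, and
$$\Phi(t_2)-\Phi(t_1)\ge\int_{t_1}^{t_2}\Phi'(t)\,dt\qquad(0<t_1<t_2).\tag{16}$$

**The derivative of $\Phi$.** Fix a noncritical $t>0$ at which $\Phi$ is differentiable. Use (12) and Proposition 9 with $U=U_t$ and $\beta=\beta(t)$.

Let $u$ be the nondecreasing rearrangement of $1/|\nabla g|$ with respect to arc length on $\partial U_t$. It is defined on $[0,\ell(\partial U_t)]$, and $\int ds/u=2\pi$ by (15).

Take the optimal system at $Y$ supplied by Proposition 9, with uncovered boundary $\Gamma_Y$. Use the same discs and the induced grouping for $U_{t-h}$. The coarea formula gives
$$\liminf_{h\downarrow0}\frac{\Psi_t(Y)-\Psi_{t-h}(Y)}h\ge\int_{\Gamma_Y}\frac{d\ell}{|\nabla g|}\ge\int_0^{\lambda(Y)}u(s)\,ds .$$
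Write $\Phi(t)-\Phi(t-h)$ as
$$\big[f(t,\beta(t))-f(t,\beta(t-h))\big]+\big[f(t,\beta(t-h))-f(t-h,\beta(t-h))\big].$$
Applying Fatou's lemma to the second bracket, we obtain
$$\Phi'(t)\ge-\beta'J+\frac1{2\pi}\int W(s)u(s)\,ds,\qquad W(s)=\int_{\{Y:\lambda(Y)>s\}}(-w'(Y))\,dY.\tag{17}$$

Since $\lambda$ is nondecreasing, the last domain of integration is a half-line or is empty. Hence $\int\sqrt W\,ds=\int\sqrt w\,d\lambda$. Now use (12), (13) and
$$4q\int_0^M\frac{\sqrt{M^2-y^2}}{\beta^2+y^2}\,dy=2\pi\big(\sqrt{1+q^2}-q\big).$$
They give
$$\int\sqrt W\,ds=2\pi\sqrt\beta\,\Big((J+1)\sqrt{1+q^2}-q\Big)\ge2\pi\sqrt{\beta(J^2+2J)} .$$
The inequality is Cauchy–Schwarz for the vectors $(\sqrt{J^2+2J},1)$ and $(1,q)$. By Cauchy–Schwarz again, $\int Wu\,ds\ge\frac1{2\pi}\big(\int\sqrt W\,ds\big)^2$. So (17) becomes
$$\Phi'(t)\ge\beta(J^2+2J)-\beta'J=2\big(J\sinh t-e^{-t}\big)^2-2e^{-2t}\ge-2e^{-2t}.\tag{18}$$

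**The two ends.** As $t\to\infty$ we have $|U_t|\sim\pi e^{2t}$, because $p$ is monic. Since $\Psi_t\le|U_t|$,
$$\limsup_{t\to\infty}\Phi(t)\le\lim_{t\to\infty}\frac{|U_t|}{2\pi\beta(t)}=1 .$$
At the other end, monotonicity in $t$ gives
$$\liminf_{t\downarrow0}\Phi(t)\ge\lim_{\beta\downarrow0}f(0,\beta)=\tfrac14\Psi_0'(0+).$$
By (16) and (18),
$$\tfrac14\Psi_0'(0+)\le1+\int_0^\infty2e^{-2t}dt=2 .$$
By concavity, $\Psi_0(y)\le8y$ for all $y>0$.

**The cover.** For each $y>0$ we therefore have at most $n$ discs that cover $U_0$ except for area at most $8y$, and whose radii satisfy $\sum S(r_i,y)\le8y$. Since $S(r,y)\ge4y(r-y)$, we get $\sum r_i\le2+ny$. We may assume that all these discs meet $\bar U_0$.

Let $y\to0$ along a sequence for which the centres and radii converge. The limiting closed discs have $\sum r_i\le2$ and cover almost all of the open set $U_0$. Their union is closed, so it contains $\bar U_0=\{|p|\le1\}$. ∎

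## 6. Proof of Corollary 2

(a) Capacity equals the Chebyshev constant [11]. So there is a monic $p$, of some degree $n$, with $|p|\le(\operatorname{cap}K+\varepsilon/2)^n$ on $K$. Rescale and apply Theorem 1. A segment of length $4$ has capacity $1$, which gives the equality statement.

(b) The exceptional set $O$ is bounded and open. Let $K\subset O$ be a nonpolar compact set with equilibrium measure $\mu_K$. Frostman's theorem gives
$$\log\operatorname{cap}K\le\iint\log|z-\zeta|\,d\mu_K(z)\,d\mu(\zeta)\le\log H .$$

Exhaust $O$ by compact sets $K_m$. By (a), cover $K_m$ by discs of radii $r_{m,1}\ge r_{m,2}\ge\cdots$ with sum at most $2H+1/m$. Pass to a subsequence along which, for each $j$, the $j$th disc converges, with limiting radius $r_j$. Let $B_j$ be the concentric open disc of radius $r_j+\varepsilon2^{-j-1}$.

Fix $m_0$ and $k$. For large $m$, the first $k$ discs lie in $B_1,\dots,B_k$. The others then cover $K_{m_0}\setminus\bigcup B_j$. Their radii are at most $(2H+1)/k$, and have sum at most $2H-\sum_{j\le k}r_j+o(1)$.

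Hence $K_{m_0}\setminus\bigcup B_j$ has one-dimensional spherical Hausdorff measure, normalized by radii, at most $2H-\sum_j r_j$. By continuity of measure, the same holds for $O\setminus\bigcup B_j$. Cover this set by discs whose radii have sum at most $2H-\sum_j r_j+\varepsilon/2$, and add the discs $B_j$. ∎

## References

1. T. F. Bloom, *Erdős Problems*, Problem 509, erdosproblems.com/509.
2. P. Borwein, The arc length of the lemniscate $\{|p(z)|=1\}$, *Proc. Amer. Math. Soc.* 123 (1995), 797–799.
3. H. Cartan, Sur les systèmes de fonctions holomorphes à variétés linéaires lacunaires et leurs applications, *Ann. Sci. École Norm. Sup.* (3) 45 (1928), 255–346.
4. P. Erdős, Some unsolved problems, *Magyar Tud. Akad. Mat. Kutató Int. Közl.* 6 (1961), 221–254.
5. A. Eremenko and W. Hayman, On the length of lemniscates, *Michigan Math. J.* 46 (1999), 409–415; arXiv:0805.2295.
6. B. von Kerékjártó, *Vorlesungen über Topologie I*, Springer, 1923.
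7. G. Pólya, Beitrag zur Verallgemeinerung des Verzerrungssatzes auf mehrfach zusammenhängende Gebiete, *Sitzungsber. Preuss. Akad. Wiss.* (1928).
8. G. Pólya and G. Szegő, *Isoperimetric Inequalities in Mathematical Physics*, Princeton University Press, 1951.
9. Ch. Pommerenke, On some problems by Erdős, Herzog and Piranian, *Michigan Math. J.* 6 (1959), 221–225.
10. Ch. Pommerenke, Einige Sätze über die Kapazität ebener Mengen, *Math. Ann.* 141 (1960), 143–152.
11. T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.
12. R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
13. T. Tao, The maximal length of the Erdős–Herzog–Piranian lemniscate in high degree, arXiv:2512.12455.
14. T. Zhang, A proof of the Erdős–Herzog–Piranian lemniscate conjecture, arXiv:2611.12830.
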